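# Singular flat bands with weak disorder: level density and vanishing inverse participation ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a tight-binding Hamiltonian whose flat band has a discontinuous Bloch projector $P$, as on the checkerboard, kagome, Lieb and pyrochlore lattices, perturbed by on-site disorder $wV$. For a class of distributions that includes the Gaussian, we prove that the weak-disorder Hamiltonian $PVP$ almost surely has no eigenvalues. It follows that the average inverse participation ratio of the flat band states tends to zero as $w\to0$ and the system size tends to infinity, in any order. The same proof shows that Anderson models with dipolar hopping of order $|x-y|^{-d}$ have no eigenvalues at any disorder strength. This proves a conjecture of Jiang and Shi.

## I. Introduction

A flat band has no kinetic energy, so even very weak disorder determines its eigenstates. Shukla [1,2] studied this regime with a diffusion equation for Gaussian matrix ensembles. She argued that the rescaled level density and the inverse participation ratio (IPR) are insensitive to the disorder strength. For the checkerboard lattice with $N$ sites she obtained an IPR of order $N^{-1/2}$. That derivation is approximate, and its size dependence comes from a numerically measured fractal dimension. It therefore does not establish that the IPR vanishes.

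The reason to expect delocalization was given by Chalker, Pickles and Shukla [3]. At certain band touchings, now called singular [4,5], the flat band projector decays only as $|x-y|^{-d}$. This is the marginal power in the resonance counting of Anderson [6] and Levitov [7]. Numerical studies find critical states in these bands [2,3,8] and in the equivalent impedance networks [9]. For the related problem of surface plasmons, Stockman, Faleev and Bergman [10] argued that the modes cannot all be strongly localized.

Rigorous work on power-law hopping stops short of this exponent. For hopping $O(|x-y|^{-r})$ with $r>d$ and a bounded site density, strong disorder gives pure point spectrum [11,12]. Jiang and Shi [12] conjecture that at $r=d$ some such model fails to have pure point spectrum at arbitrarily strong disorder. Aizenman and Warzel [13] give sufficient conditions for delocalization by resonances, but these require estimates on tunnelling amplitudes in the disordered system. We know of no earlier proof that eigenvalues are absent for a singular flat band or for dipolar hopping.

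We give such a proof at all energies, without a small parameter. Suppose that localized states exist. Resonance counting then makes the Green function absolutely summable between most sites near the real axis. Far from the axis it inherits the nonsummable tail of the projector. A contour integral shows that these two facts are incompatible. The main new ingredient is a bound on the operator norm of the Green function, which controls the errors in this integral.

Section II introduces the lattices and states the results. Section III derives two estimates on the Green function, and Section IV uses them to exclude eigenvalues. Section V treats the level density and the IPR, and Section VI treats dipolar hopping. Section VII lists what remains open.

## II. Tight-binding lattices with singular flat bands

### A. Clean limit

Sites are labelled $x=(n,a)$, with unit cell $n\in\mathbb Z^d$ and orbital $a=1,\dots,m$. A bounded periodic operator $X$ has Bloch matrix
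$$X_{ab}(k)=\sum_n X\big((n,a),(0,b)\big)\,e^{-ik\cdot n}.$$
We call $X$ **singular** if, for some $k_0$, the limit
$$X_*(\xi)=\lim_{t\downarrow0}X(k_0+t\xi)$$
exists for almost every $\xi\in\mathbb R^d$ and is not almost everywhere constant.

Let $H_0$ be a periodic Hamiltonian of finite range with a flat band at energy zero, and let $P$ project onto its kernel. We call $P$ **connected** if the sites with $P(x,x)>0$, joined whenever $P(x,y)\ne0$, form a connected graph.

**(a) Checkerboard lattice.** The sites are the bonds of the square lattice, and $H_0=D^*D$ with $D(k)=(1+e^{-ik_1},\,1+e^{-ik_2})$. This is the model studied numerically in [1]. At $k_0=(\pi,\pi)$ one finds $P_*=1-\xi\xi^T/|\xi|^2$.

**(b) Lieb lattice.** Here $H_0$ has off-diagonal blocks $D$ and $D^*$. The flat band lives on the bond sites and has the same projector as in (a).

**(c) Kagome and pyrochlore lattices** ($d=2,3$). Again $H_0=D^*D$, where $D(k)$ has rows $(1,\dots,1)$ and $(e^{-ik_1},\dots,e^{-ik_d},1)$. At $k_0=0$, $P_*$ projects onto the orthogonal complement of $(1,\dots,1)$ and $(\xi,0)$, so it depends on $\xi$.

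These projectors are also connected. Restricting a flat band state to a connected component gives another flat band state. The alternating state on an elementary loop has no proper nonzero piece of this kind, so each loop lies in one component. Any two sites of the flat band are linked by a chain of overlapping loops.

### B. Effect of disorder

We take $H=H_0+wV$, where $V$ is diagonal with independent, identically distributed entries. Throughout, **their density $\rho$ is bounded, is bounded away from zero on every compact interval, and has finite second moment $v^2$.** Gaussian disorder is an example.

The weak-disorder Hamiltonian [3] is $A=PVP$, acting on $\operatorname{Ran}P$. Since $V$ is unbounded, we first check that it is well defined. For a translation covariant random operator put
$$\|X\|_\tau^2=\sum_a\mathbb E\|X\delta_{(0,a)}\|^2 .$$
Translation invariance gives $\|X\|_\tau=\|X^*\|_\tau$. Let $V^{(j)}=V\mathbf 1(|V|\le j)$ and $G_j=P(PV^{(j)}P-z)^{-1}P$. Then
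$$\|(V-V^{(j)})G_j\|_\tau\le\|V-V^{(j)}\|_\tau/|\operatorname{Im}z|\to0 .$$
Hence $(PVP-z)G_j\delta_x\to P\delta_x$ almost surely along a subsequence. Taking $z=\pm i$ shows that $PVP$ is essentially self-adjoint on $\operatorname{Ran}P\cap\operatorname{dom}V$, a domain which almost surely contains every $P\delta_x$. We write $A$ for the closure. Its resolvent $G$, extended by zero on $\ker P$, satisfies
$$\|G-G_j\|_\tau\le\|V-V^{(j)}\|_\tau/|\operatorname{Im}z|^2.\tag{1}$$

### C. Main results

**Theorem 1.** *In each of the following cases, $A$ almost surely has no eigenvalues.*

1. *$A=PVP$ on $\operatorname{Ran}P$, with $P$ singular and connected.*
2. *$A=T+V$, where $T$ is bounded, self-adjoint, periodic and singular, and its nonzero matrix elements connect all sites.*

Now place $H$ on a torus with $N=mL^d$ sites. Let $e_j$ be its eigenvalues and $\psi_j$ orthonormal eigenvectors, and put $I_2(\psi)=\sum_x|\psi(x)|^4$. Let $\mu_x$ be the spectral measure of $PVP$ for the vector $P\delta_x$, and set $\nu=m^{-1}\sum_a\mathbb E\mu_{(0,a)}$.

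**Theorem 2.** *Let $J$ be a compact interval of positive length, and let $w\downarrow0$ and $L\to\infty$ in any manner. For every flat band,*
$$N^{-1}\,\mathbb E\,\#\{j:e_j\in wJ\}\to\nu(J)>0.\tag{2}$$
*If $P$ is singular and connected, then also*
$$\frac{\mathbb E\sum_{e_j\in wJ}I_2(\psi_j)}{\mathbb E\,\#\{j:e_j\in wJ\}}\to0.\tag{3}$$

Equation (2) makes precise the familiar projection onto the flat band. The new results are Theorem 1 and (3). Some hypothesis on $P$ is needed for them. On the cross-stitch lattice of [1], for example, $PVP$ is diagonal in the antisymmetric dimer states, which have $I_2=1/2$.

## III. The Green function on regular sites

### A. Basic identities

In Sections III and IV, $A$ is either operator of Theorem 1. We discard orbitals with $P\delta_x=0$, since they play no role in $PVP$. Write $z=E+i\eta$ with $\eta>0$, and $g_x=G(x,x;z)$. The restriction of the matrix $G$ to a set $S$ is denoted $G_S$. We have
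$$\operatorname{Im}G=\eta\,G^*G=\eta\,GG^*.\tag{4}$$
Together with the resolvent identity, this gives
$$\|G_S(z')-G_S(z)\|\le2\|\operatorname{Im}G_S(z)\|\qquad\text{if }|z-z'|\le\min(\eta,\eta').\tag{5}$$

Changing $V_y$ is a rank-one perturbation. Thus $g_y=(V_y-\Sigma_y)^{-1}$, where $\Sigma_y$ does not depend on $V_y$, and (4) gives $\operatorname{Im}\Sigma_y\ge\eta$. If primes refer to another value of $V_y$, then
$$G'=G+\frac{g_y'-g_y}{g_y^2}\,G\delta_y\delta_y^*G,\qquad \frac{G'\delta_y}{g'_y}=\frac{G\delta_y}{g_y},\qquad \frac{\delta_y^*G'}{g'_y}=\frac{\delta_y^*G}{g_y}.\tag{6}$$
Integration over $V_y$ alone gives
$$\int\operatorname{Im}g_y\;\rho(V_y)\,dV_y\le\pi\|\rho\|_\infty.\tag{7}$$

For $M\ge1$, call a site **$M$-regular at $z$** if
$$|V_x|\le M,\qquad M^{-1}\le|g_x|\le M,\qquad\operatorname{Im}g_x\le M\eta .$$
In this section, $c$ and $C$ are positive constants depending only on $M$ and $\rho$.

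### B. Counting resonances

The first estimate is a version of the resonance counting in [6,7,13]. Put $\theta(t)=\min(|t|,|t|^2/\eta)$ and
$$r_y^M=\sum_{x\ M\text{-regular}}\big[\theta(G(x,y))+\theta(G(y,x))\big].$$

**Lemma 1.** *For $\eta\le1$, $\ \mathbb E\big[r_y^M\,\mathbf 1(y\text{ is }M\text{-regular})\big]\le C$.*

*Proof.* If $y$ is regular, its row and column of $G$ have squared norm at most $M$, by (4). Hence the sites $x$ for which $|G(x,y)|$ or $|G(y,x)|$ exceeds $1/(2M)$ contribute at most $C$. These include $x=y$.

For any other regular $x$, the $2\times2$ block $G_{\{x,y\}}$ has an inverse of norm at most $2M$. Put
$$\Sigma=\operatorname{diag}(V_x,V_y)-G_{\{x,y\}}^{-1}.$$
Then $\|\Sigma\|\le3M$ and $\|\operatorname{Im}\Sigma\|\le8M^3\eta$. Let $\Omega_x$ be the event that the block is invertible and these two bounds hold. By the resolvent identity, neither $\Omega_x$ nor $\Sigma$ depends on $(V_x,V_y)$. For the pairs under consideration, $|G(x,y)|\le2M^2|\Sigma_{xy}|$.

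Now condition on the other potentials, assume $\Omega_x$, and vary $(V_x,V_y)$. We have
$$G(x,y)=\frac{\Sigma_{xy}}{(V_y-\Sigma_{yy})(V_x-\Sigma_x)},\qquad\Sigma_x=\Sigma_{xx}+\frac{\Sigma_{xy}\Sigma_{yx}}{V_y-\Sigma_{yy}}.$$
Let $t=\max(|\Sigma_{xy}|,\eta)$, and restrict to $t\le V_y-\operatorname{Re}\Sigma_{yy}\le2t$. Since $\Sigma_{yx}=\overline{\Sigma_{xy}}+O(\eta)$, we get $|\Sigma_x|\le C$ and $\operatorname{Im}\Sigma_x\le C\eta$.

Restrict further to $|V_x-\operatorname{Re}\Sigma_x|\le\eta$. This region has probability at least $ct\eta$, and on it $|G(x,y)|\ge c|\Sigma_{xy}|/(t\eta)$. Therefore
$$\eta\,\mathbb E|G(x,y)|^2\ge c\,\mathbb E\big[\mathbf 1_{\Omega_x}\theta(\Sigma_{xy})\big].$$
By (4) and (7), the left side sums over $x$ to at most $\pi\|\rho\|_\infty$. The terms $G(y,x)$ are treated in the same way. ∎

### C. A bound on the norm

The general bound $\|G\|\le1/\eta$ is too weak for our purpose. After a small fraction of the regular sites is discarded, it can be replaced by a power of a logarithm.

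**Lemma 2.** *There is $\eta_1(M)>0$ with the following property. Let $\eta\le\eta_1$ and $\lambda\ge1$. Let $\Lambda$ be a set of $N$ sites, and put $p=\ln(2N/\eta)$. Then there is a random set $S\subset\Lambda$ of $2M$-regular sites such that*
$$\|G_S\|\le5\lambda,\qquad\mathbb E\,\#\{x\in\Lambda\setminus S:\ x\text{ is }M\text{-regular}\}\le Cp^{3/2}\lambda^{-1/2}N .$$

The idea is that a resonant site acts, on average, as an absorber and damps the large singular values of $G_S$. We compare the creation of a resonance with its removal. The use of a trace exponential and the Golden–Thompson inequality is borrowed from matrix concentration theory [14].

*Proof.* If $\lambda\ge1/\eta$, take all $M$-regular sites. The remaining case has four steps.

**Step 1: choice of $S$.** Let $\mathcal D=\{g:M^{-1}\le|g|\le M,\ \operatorname{Im}g\le M\eta\}$ and
$$h_x=\mathbf 1(|V_x|\le M)\,\big(1-\operatorname{dist}(g_x,\mathcal D)/\eta\big)_+ .$$
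Then $h_x=1$ on $M$-regular sites. For small $\eta$, every site with $h_x>0$ is $2M$-regular.

For a square matrix $X$ write $X^\sharp=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$. Define
$$W_S=\exp\big\{p\,[(G_S/\lambda-i)^\sharp-3]\big\},\qquad\Psi=\min_{S}\Big[\sum_{x\in\Lambda\setminus S}h_x+\operatorname{tr}W_S\Big],\tag{8}$$
where $S$ ranges over subsets of $\{x\in\Lambda:h_x>0\}$. Let $S$ be the first minimizer in a fixed ordering. Put $W=W_S$, $Z=\operatorname{tr}W$ and $B=G_S-i\lambda$.

For a Hermitian matrix $X$ and a projection $\Pi$, Jensen's inequality gives $\operatorname{tr}_{\operatorname{Ran}\Pi}e^{\Pi X\Pi}\le\operatorname{tr}\Pi e^X$. Thus deleting a site lowers the trace by at least the sum of its two diagonal entries of $W$. By minimality, that sum is at most 1. It follows that $Z\le N\le e^p$, and so
$$\|B\|\le4\lambda,\qquad\|G_S\|\le5\lambda .$$

For $a,b\in\mathbb C^S$ put $|a|_+=\|W^{1/2}(a,0)\|$ and $|b|_-=\|W^{1/2}(0,b)\|$. The diagonal entries of $W$ are at most 1, and $W$ commutes with $B^\sharp$. Hence
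$$|a|_\pm\le\|a\|_{\ell^1},\qquad|G_S\delta_y|_+\le5\lambda,\qquad|G_S^*\delta_y|_-\le5\lambda\quad(y\in S).\tag{9}$$

Suppose that $\kappa ab^*$ is added to $G_S$, where
$$\alpha:=(p/\lambda)\,|\kappa|\max(\|a\|^2,\|b\|^2)\le1.$$
We use the Golden–Thompson inequality $\operatorname{tr}e^{X+Y}\le\operatorname{tr}e^Xe^Y$, and $e^Y\le1+Y+Y^2$ for $\|Y\|\le1$. They show that the trace in (8) increases by at most
$$\frac p\lambda\Big[\operatorname{tr}W(\kappa ab^*)^\sharp+\alpha|\kappa|\big(|a|_+^2+|b|_-^2\big)\Big],\qquad\text{where}\quad|\operatorname{tr}W(\kappa ab^*)^\sharp|\le2|\kappa|\,|a|_+|b|_- .\tag{10}$$

**Step 2: the effect of absorption.** An eigenvector of $B^\sharp$ with eigenvalue $\sigma\ge2\lambda$ has the form $(s',s)/\sqrt2$, with unit vectors satisfying $Bs=\sigma s'$ and $B^*s'=\sigma s$. Since $\operatorname{Im}G_S\ge0$, we have $\sigma\operatorname{Im}\langle s,s'\rangle\ge-\lambda$. The expectation of $(iG_S^2)^\sharp$ in this eigenvector is
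$$\operatorname{Re}\,i\langle\sigma s-i\lambda s',\,\sigma s'+i\lambda s\rangle=-(\sigma^2+\lambda^2)\operatorname{Im}\langle s,s'\rangle-2\sigma\lambda\le\frac{\lambda^3}\sigma-\sigma\lambda\le-\lambda^2 .$$
The other eigenvectors have total weight at most $2Ne^{-p}=\eta$ in $W$. Therefore
$$\operatorname{tr}W(iG_S^2)^\sharp\le-\lambda^2Z+26\lambda^2\eta.\tag{11}$$

**Step 3: creating and removing a resonance.** Put $r=(\lambda/p)^{1/2}$. We show that
$$\mathbb EZ\le CN/r\qquad\text{for }1\le\lambda\le1/\eta.\tag{12}$$
Since $Z\le N$, we may assume that $r$ exceeds a large constant.

Let $y$ be $2M$-regular in $V$, and write $g=g_y$ and $\Gamma=\operatorname{Im}\Sigma_y$. Then $|\Sigma_y|\le4M$ and $\eta\le\Gamma\le C\eta$. Obtain $V'$ by moving $V_y$ to a value $v'$ with $|v'-\operatorname{Re}\Sigma_y|\le\Gamma$. Now $|g'|$ is comparable to $1/\eta$, so $h'_y=0$ for small $\eta$. By (6),
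$$G'=G+\kappa\,G\delta_y\delta_y^*G,\qquad G=G'+\kappa'\,G'\delta_y\delta_y^*G',\qquad|\kappa|\le C/\eta,\quad|\kappa'|\le C\eta .$$
If $h'_x>0$, row and column $x$ of $G'$ have norm at most $\sqrt{2M}$. Then (6) gives
$$|G(x,y)|+|G(y,x)|\le C\eta,\qquad|g'_x-g_x|\le C\eta.\tag{13}$$
So there is $M'=M'(M)$ such that every site with $h_x>0$ or $h_x'>0$ is $M'$-regular in $V$.

Call $y$ *admissible* if $y\in S$ and $r_y^{M'}\le r$, both in the configuration $V$. By Lemma 1, the mean number of inadmissible sites of $S$ is at most $CN/r$. For $x\ne y$ we have $|h_x'-h_x|\le\min(1,C|G(x,y)G(y,x)|/\eta^2)$. For admissible $y$ this yields
$$\sum_x|h_x'-h_x|\le Cr/\eta.\tag{14}$$

Define a measure on pairs $(V,V')$ by
$$d\mathbb P_y=\mathbb P(dV)\,\mathbf 1(y\text{ admissible})\;\tfrac2\pi|g|^2\,\mathbf 1\big(|v'-\operatorname{Re}\Sigma_y|\le\Gamma\big)\,dv'.$$
For fixed $V$, its mass in $v'$ is at most $C\eta$. Its $V'$-marginal is at most $C\,\mathbb P$, because $\rho$ is bounded below on compact sets. Since $\kappa=(g'-g)/g^2$,
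$$\tfrac2\pi|g|^2\int\kappa\,dv'=\frac{2\bar g}{\pi g}\Big(\frac{i\pi}2-2\Gamma g\Big)=i+O(\eta).\tag{15}$$
We bound the two terms of the identity
$$0=\sum_y\int(\Psi'-\Psi)\,d\mathbb P_y+\sum_y\int(\Psi-\Psi')\,d\mathbb P_y\tag{16}$$
using different trial sets.

*First term.* Call $x\in S$ *near* if $|G(x,y)|$ or $|G(y,x)|$ exceeds $\eta$. There are at most $r/\eta$ near sites. As a trial set for $V'$, take $S$ without the near sites and without the sites where $h'_x=0$. By (14), the sum in (8) increases by at most $Cr/\eta$.

Let $a=G_S\delta_y$ and $b=G_S^*\delta_y$. Obtain $\tilde a,\tilde b$ by setting their near entries to zero. Then
$$\|\tilde a\|^2,\ \|\tilde b\|^2\le\eta r,\qquad\|a-\tilde a\|_{\ell^1},\ \|b-\tilde b\|_{\ell^1}\le r .$$
On the trial set, $G'$ is a restriction of $G_S+\kappa\tilde a\tilde b^*$, and restriction can only lower the trace. We may therefore apply (10), with $\alpha\le Cpr/\lambda=C/r$. By (9) and (15), the weighted integral of $\Psi'-\Psi$ over $v'$ is at most
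$$\frac p\lambda\operatorname{tr}W(iab^*)^\sharp+C\big(r+pr+p\eta\lambda+p\lambda/r\big).$$
The four errors come from the sum in (8), the near entries, the remainder in (15), and the quadratic term in (10). Each is at most $Cp\lambda/r=Cp^2r$.

The matrices $ab^*$ sum over all $y\in S$ to $G_S^2$. By (9), including an inadmissible $y$ changes the main term by at most $50p\lambda$. Using (11), we find that the first term of (16) is at most
$$-p\lambda\,\mathbb EZ+Cp\lambda N/r .$$

*Second term.* Let $S'$ be the minimizer for $V'$, and now use the norms $|\cdot|_\pm$ defined by $W'$. As a trial set for $V$, take $\{x\in S':h_x>0\}$. By (14), the sum in (8) contributes at most $CrN$ after integration and summation over $y$.

Put $a'=\mathbf 1_{S'}G'\delta_y$ and $b'=\mathbf 1_{S'}G'^*\delta_y$. By (6), (13) and admissibility, their squared norms are at most $Cr/\eta$. So (10) applies to $\kappa'a'b'^*$ with $\alpha\le C/r$, and the trace increases by at most
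$$C\,\frac p\lambda\,\eta\,\big(|a'|_+^2+|b'|_-^2\big).$$
This bound is nonnegative and depends only on $V'$ and $y$. By (4) and $\|\operatorname{Im}G'_{S'}\|\le5\lambda$, its sum over all $y$ is at most $CpZ'\le CpN$. The bound on the marginal now shows that the second term of (16) is at most $C(p+r)N$.

Inserting both estimates in (16) proves (12).

**Step 4: the number of discarded sites.** Let $\lambda_j=\lambda(1+1/p)^j$. Use the minimizer for $\lambda_{j+1}$ as a trial set for $\lambda_j$. The exponent in (8) changes by $G_S^\sharp/\lambda_{j+1}$, which has norm at most 5. Hence
$$\Psi(\lambda_j)\le\Psi(\lambda_{j+1})+e^5Z(\lambda_{j+1}).$$
At the first $\lambda_j\ge1/\eta$, keeping every site with $h_x>0$ shows that $Z\le\Psi\le\eta$. Summing (12) over the earlier indices gives
$$\mathbb E\Psi(\lambda)\le C\eta+CN\sum_j(p/\lambda_j)^{1/2}\le Cp^{3/2}\lambda^{-1/2}N .$$
Each $M$-regular site outside $S$ contributes 1 to $\Psi$. ∎

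## IV. Absence of eigenvalues

We now prove Theorem 1. We use the classical fact that the Stieltjes transform of a nonzero finite complex measure has finite, nonzero boundary values almost everywhere [15].

### A. A zero-one law

Let $Y_x(E)=\lim_{\eta\downarrow0}\|G(E+i\eta)\delta_x\|^2$. The next lemma combines the Simon–Wolff criterion [16] with a zero-one law of the kind proved in [13]. We include a proof for the present setting.

**Lemma 3.** *Suppose that $A$ has an eigenvalue with positive probability. Then there is a deterministic set $\mathcal E$ of positive measure such that, for each $E\in\mathcal E$, almost surely $Y_x(E)<\infty$ for all $x$.*

*Proof.* Let $x\ne y$ be joined by a nonzero element of $P$, or of $T$. Then $G(y,x)$ and $g_y$ have finite nonzero boundary values at almost every $E$. Fix such an $E$. Take two distinct values of $V_y$, both different from $\Sigma_y(E+i0)$. By (6),
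$$G'\delta_x-G\delta_x=(g'_y-g_y)\,\frac{G(y,x)}{g_y}\,u_y,\qquad u_y=G\delta_y/g_y .$$
The scalar factor has a nonzero limit, and $u_y$ does not depend on $V_y$. If $Y_x(E)$ is finite for both values, then $\|u_y\|$ stays bounded. In that case $Y_y(E)$ is finite for every $V_y\ne\Sigma_y(E+i0)$.

Thus $Y_x<\infty$ implies $Y_y<\infty$ for almost every $(E,V)$. By connectedness and ergodicity, at almost every $E$ the $Y_x$ are either almost surely all finite or almost surely all infinite.

Suppose the second alternative holds at almost every $E$. The set of energies where $\|u_x\|$ stays bounded is then almost surely null, and it does not depend on $V_x$. It contains every atom of the spectral measure at $x$, because $\|u_x\|^2\to1/q$ at an atom of mass $q$. By (7), the average of that spectral measure over $V_x$ is absolutely continuous. Hence there are almost surely no atoms, and so no eigenvalues. ∎

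From now on we assume, for a contradiction, that the set $\mathcal E$ exists.

### B. Detecting the singularity

Let $X$ stand for $P$ or $T$. Since $X_*$ is not constant, there are orbitals $a,b$ and a function $\varphi\in C_c^\infty(\mathbb R^d)$ with
$$\int\varphi=0,\qquad\int|\varphi|=1,\qquad c_0:=\int\varphi\,(X_*)_{ab}\ne0 .$$
For a large integer $K$, average over $K$ dyadic scales:
$$\varphi_K(k)=\frac1K\sum_{j=K+1}^{2K}2^{jd}\varphi\big(2^j(k-k_0)\big).$$
Let $\Lambda$ be a cube of side $L=8^K$, with $N=mL^d$ sites. Let $f_{k,a}$ be the normalized plane wave on orbital $a$ of $\Lambda$. For a matrix $F$ on $\Lambda$, define
$$\ell(F)=\int\varphi_K(k)\,\langle f_{k,a},Ff_{k,b}\rangle\,dk .$$
Because $|\hat\varphi(t)|\le C\min(|t|,|t|^{-1})$, the sum $\sum_j|\hat\varphi(2^{-j}n)|$ is bounded uniformly in $n$. We therefore have two bounds:
$$|\ell(F)|\le\|F\|,\qquad|\ell(F)|\le\frac C{KN}\sum_{x,y}|F(x,y)|.\tag{17}$$

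The quantity $\langle f_{k,a},Xf_{k,b}\rangle$ is $X_{ab}$ convolved with a Fejér kernel of width $8^{-K}$. This is much finer than the smallest scale $4^{-K}$ in $\varphi_K$, so the convolution changes $\varphi_K$ by $o(1)$ in $L^1$. Dominated convergence then gives $\ell(X_\Lambda)\to c_0$.

The functions $\Phi_K(z)=\mathbb E\,\ell(G_\Lambda(z))$ are analytic and bounded by $1/\eta$. For $A=PVP$, the identity $zG+P=GVP$ gives
$$|z\Phi_K(z)+\ell(P_\Lambda)|\le v/\eta .$$
For $A=T+V$ we use $z^2G+z+A=AGA$. Since $\ell$ vanishes on diagonal matrices,
$$|z^2\Phi_K(z)+\ell(T_\Lambda)|\le(\|T\|+v)^2/\eta .$$
By Montel's theorem, a subsequence of $\Phi_K$ converges to an analytic function $\Phi$. These estimates show that $\Phi\not\equiv0$. We keep $K$ in this subsequence.

Let $\omega(z,U)=\pi^{-1}\int_U\eta\,|t-z|^{-2}dt$ denote harmonic measure. The open set where $\omega(z,\mathcal E^c)<1/800$ is nonempty, by the Lebesgue density theorem. We can therefore fix $z_0=E_0+i\eta_0$ with
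$$\Phi(z_0)\ne0,\qquad\omega(z_0,\mathcal E^c)<1/800.\tag{18}$$

### C. The contour integral

**Regular energies.** For $M\ge2$, let $\mathcal E_x$ be the set of $E$ with $Y_x(E)\le M/9$ and $2/M\le|g_x(E+i0)|\le M/2$. Take it to be empty if $|V_x|>M$. As $M\to\infty$, these sets almost surely increase to cover almost all of $\mathcal E$. Hence
$$\delta(M):=\max_x\mathbb P\big[\omega(z_0,\mathcal E_x^c)>1/800\big]\to0 .$$
Fix $M$. Constants below may depend on $M$, $z_0$ and the model, but not on $K$.

Choose a power of two $\eta_*<\eta_0/2$, sufficiently small in terms of $M$. Tile the strip $L^{-d}\le\eta\le\eta_*$ by the squares $Q=I\times[|I|,2|I|]$, where $I$ runs over dyadic intervals. There are $O(K)$ rows.

If $I$ contains a point $t\in\mathcal E_x$, the resolvent identity gives, for $z\in Q$,
$$\|G(z)\delta_x\|^2\le9Y_x(t),\qquad|g_x(z)-g_x(t+i0)|\le5\eta Y_x(t).$$
In that case $x$ is $M$-regular throughout $Q$.

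**Selected sites.** Apply Lemma 2 at the centre of each square, with $\lambda=K^6$, and call the resulting set $S_Q$. By (5), throughout $Q$ the sites of $S_Q$ are $9M$-regular and
$$\|G_{S_Q}(z)\|\le15K^6.\tag{19}$$
Treat the half-plane $Q_0=\{\eta\ge\eta_*\}$ as one more tile, with $S_{Q_0}=\Lambda$. It also satisfies (19) for large $K$.

Let $U_x$ be the union of the bases $I$ of the squares with $x\notin S_Q$. For each such square, either $I$ misses $\mathcal E_x$, or $x$ is a regular site discarded by Lemma 2. Here $p\le CK$, and the bases in each row have total harmonic measure 1. So the second possibility contributes at most
$$CK\cdot K^{3/2}K^{-3}=CK^{-1/2}$$
to $N^{-1}\sum_x\mathbb E\,\omega(z_0,U_x)$. By Markov's inequality, the set $\Lambda'=\{x\in\Lambda:\omega(z_0,U_x)\le1/400\}$ satisfies
$$\mathbb E|\Lambda\setminus\Lambda'|/N\le\delta(M)+CK^{-1/2}.\tag{20}$$

**Analytic weights.** We suppress each site on the squares where it is missing. The weights are outer functions, as in the classical boundary uniqueness theorems [15]. For $x\in\Lambda'$, choose an analytic $\zeta_x$ with $\operatorname{Re}\zeta_x=\omega(\cdot,U_x)$ and put
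$$\chi_x(z)=K^{-80[\zeta_x(z)-\zeta_x(z_0)]}.$$
Put $\chi_x=0$ for $x\notin\Lambda'$. On a square with base $I$ we have $\omega(z,I)\ge\pi^{-1}\arctan\frac12>\frac18$. Consequently
$$|\chi_x|\le K^{1/5}\ \text{ everywhere},\qquad|\chi_x|\le K^{1/5-10}\ \text{ on }Q\text{ if }x\notin S_Q.\tag{21}$$

With $\chi=\operatorname{diag}(\chi_x)$, define the analytic functions
$$F_Q(z)=\ell\big(\chi(z)\mathbf 1_{S_Q}G(z)\mathbf 1_{S_Q}\chi(z)\big).$$
Let $\Theta(z)=\eta_0/[\pi(z-z_0)(z-\bar z_0)]$. Since $\chi(z_0)=\mathbf 1_{\Lambda'}$, Cauchy's theorem gives, for each realization,
$$\ell\big(\mathbf 1_{\Lambda'}G(z_0)\mathbf 1_{\Lambda'}\big)=\sum_Q\oint_{\partial Q}F_Q(z)\,\Theta(z)\,dz.\tag{22}$$
The sum includes $Q_0$. The integral of $|\Theta|$ over all edges in one row is at most $C$, so the sum converges absolutely.

**Interior edges.** An edge shared by $Q$ and $Q'$ contributes the integral of $(F_Q-F_{Q'})\Theta$. Compare both functions with the one defined by $S_Q\cap S_{Q'}$. Every site removed in this comparison obeys the second bound in (21) on that edge. By (19) and the first bound in (17),
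$$|F_Q-F_{Q'}|\le CK^{6+2/5-10}.$$
The interior edges of all rows therefore contribute at most $CK^{-13/5}$.

**Bottom edges.** These lie on $\eta=L^{-d}$, where $N\eta=m$. Use the second bound in (17), the inequality $|t|\le\theta(t)+\eta$, and Lemma 1 with $9M$ in place of $M$. At each point of these edges,
$$\mathbb E|F_Q(z)|\le\frac{CK^{2/5}}{K}(1+N\eta)\le CK^{-3/5}.$$

Thus the left side of (22) tends to zero in mean. On the other hand, plane waves have constant modulus, so
$$\big|\ell(G_\Lambda(z_0))-\ell(\mathbf 1_{\Lambda'}G(z_0)\mathbf 1_{\Lambda'})\big|\le\frac2{\eta_0}\Big(\frac{|\Lambda\setminus\Lambda'|}{L^d}\Big)^{1/2}.$$
Taking expectations, letting $K\to\infty$ and using (20), we obtain
$$|\Phi(z_0)|\le\frac2{\eta_0}\sqrt{m\,\delta(M)} .$$
The point $z_0$ was fixed before $M$. Letting $M\to\infty$ contradicts (18), and Theorem 1 follows. ∎

## V. Consequences for weakly disordered flat bands

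### A. Level density

Identify the torus with a cube centred at the origin, and let $R=(H_0/w-z)^{-1}$ on it. The rank of $H_0(k)$ is maximal outside the zero set of a nonzero trigonometric polynomial, which is closed and null. Away from this set, the Bloch matrix of $R$ converges locally uniformly to $-P(k)/z$. It is everywhere bounded by $1/\eta$.

By convergence of Riemann sums, the matrix elements of $R$ and $R^*R$ tend to those of $-P/z$ and $P/|z|^2$. Hence $R\to-P/z$ strongly, however $w\to0$ and $L\to\infty$.

For a bounded potential and $\eta>\|V\|$, the series $\sum_jR(-VR)^j$ shows that $(H/w-z)^{-1}\to G(z)$ strongly. Vitali's theorem extends the convergence of matrix elements to all $\eta>0$. The truncation estimate (1) holds equally on the torus, uniformly in $w$ and $L$. For our unbounded potentials, the diagonal elements therefore converge in mean square.

Let $\mu_x^{w,L}$ be the spectral measure of $H/w$ at $x$. We have shown that every sequence $(w,L)\to(0,\infty)$ has a subsequence along which, almost surely,
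$$\mu_x^{w,L}\to\mu_x\quad\text{vaguely}.\tag{23}$$
By (7), $\nu$ has a bounded density, so the endpoints of $J$ almost surely carry no mass. The convergence in (2) follows.

To see that $\nu(J)>0$, take a site with $P\delta_y\ne0$. The integral in (7) is bounded below whenever $\Sigma_y$ is bounded. Since $\Sigma_y(E+i0)$ is finite almost everywhere, Fatou's lemma gives the claim.

This confirms the scaling with $w$ found in [1], but corrects its Gaussian profile of variance $w^2$. For standard Gaussian $V_x$, the normalized measure $\nu/\nu(\mathbb R)$ has variance
$$\frac{\sum_xP(x,x)^2}{\sum_xP(x,x)},$$
with both sums over one cell. On the checkerboard lattice $P(x,x)=1/2$, so the variance is $1/2$. Wick's rule gives the fourth moment $\frac12+2\sum_y|P(x,y)|^4$. The off-diagonal terms $|P(x,y)|^2$ sum to $1/4$, and more than one is nonzero. The fourth moment is therefore strictly below the Gaussian value $3/4$.

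### B. Inverse participation ratio

Let $\Delta=\{(E,E):E\in J\}$. For any orthonormal eigenbasis,
$$\sum_{e_j\in wJ}|\psi_j(x)|^4\le(\mu_x^{w,L}\otimes\mu_x^{w,L})(\Delta)\le1 .$$
Since $\Delta$ is compact, (23) bounds the upper limit of the middle expression by
$$(\mu_x\otimes\mu_x)(\Delta)=\sum_{E\in J}\mu_x(\{E\})^2 .$$
This is zero by Theorem 1. Bounded convergence and translation invariance give $N^{-1}\mathbb E\sum_{e_j\in wJ}I_2(\psi_j)\to0$. Dividing by (2) proves (3) and completes the proof of Theorem 2. ∎

## VI. Dipolar hopping

For $d\ge2$, consider one orbital per cell and the lattice dipolar hopping
$$T(k)=\frac{1-\cos k_1}{\sum_{i=1}^d(1-\cos k_i)}.$$
It is bounded and singular, with $T_*=\xi_1^2/|\xi|^2$. Its derivatives of order $j$ are $O(|k|^{-j})$, so a dyadic decomposition gives $|T(x,y)|\le C(1+|x-y|)^{-d}$. Its nearest-neighbour elements are nonzero, because $T(k)$ is strictly monotone in each $\cos k_i$ for almost all values of the other variables.

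For $d=1$, take $T(k)=\mathbf 1(|k|<\pi/2)$. Its off-diagonal elements are $\sin(\pi n/2)/(\pi n)$, and it is singular at $k_0=\pi/2$.

Theorem 1 applies to $\gamma T+V$ in both cases.

**Corollary.** *In every dimension there is a bounded, real, translation invariant hopping matrix with $|T(x,y)|\le C(1+|x-y|)^{-d}$ such that, for Gaussian $V$ and each $\gamma>0$, the operator $\gamma T+V$ almost surely has no eigenvalues.*

This proves the conjecture stated after Remark 1.4 of [12], in the stronger form that the point spectrum is empty. Theorem 1.1 of [12] gives pure point spectrum for a bounded density, small $\gamma$ and any decay exponent $r>d$. That condition on $r$ is therefore sharp.

## VII. Conclusion

A singular band touching prevents localization at every energy of the weak-disorder Hamiltonian. For the checkerboard, Lieb, kagome and pyrochlore lattices with Gaussian disorder, the average IPR consequently vanishes in the joint limit of weak disorder and large size. This establishes the delocalization predicted in [1,3], without numerical input.

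Three questions remain open here. The proof gives no rate in (3), so it does not determine the fractal dimension or confirm the exponent $1/2$ proposed in [1]. It does not decide whether the continuous spectrum is singular or absolutely continuous. It also requires a density that is positive on the whole line, and so does not cover box distributions.

The results are compatible with localization at fixed $w>0$. In that case they show that the typical participation number diverges as $w\to0$.
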